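\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,tabularx}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\sss}{\mathbb{S}}
\newcommand{\ttt}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\SL}{SL(2,\rr)}
\newcommand{\sltwo}{\mathfrak{sl}(2,\rr)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}

\begin{document}

\title{Minimal stable Hamiltonian flows on closed manifolds with vanishing
first Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a closed 3-manifold that is not a torus bundle, the Reeb vector field of
a stable Hamiltonian structure has a periodic orbit. We show that in every
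odd dimension greater than five there is a closed manifold with
$H^1=0$ and a real analytic stable Hamiltonian structure on it whose Reeb
flow is minimal, uniquely ergodic and mixing. If the 2-form of such a
structure were exact, it would be a counterexample to Weinstein's
conjecture. We also prove that Weinstein's conjecture does not extend to
transversely contact foliations in any odd codimension greater than one,
even if an orbit is only asked to return to its own leaf.
\end{abstract}

\section{Introduction}

Weinstein's conjecture predicts a periodic orbit for the Reeb vector field
of every contact form on a closed manifold $M$. Its original formulation
\cite{wein} contained the hypothesis $H^1(M;\rr)=0$. In dimension three the
conjecture is a theorem of C. H. Taubes \cite{taub}, and much less than the
contact condition is needed for its conclusion. Here we ask how much of
this remains true in higher dimensions. All manifolds will be connected.

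\begin{definition}
A vector field $X$ is geodesible if there is a 1-form $\alpha$ with
\begin{equation}\label{reeb}
\alpha(X)=1 \qquad\mbox{and}\qquad \iota_Xd\alpha=0.
\end{equation}
A stable Hamiltonian structure on a manifold of dimension $2n+1$ consists
of a 1-form $\alpha$ and a closed 2-form $\omega$ such that
$\alpha\wedge\omega^n$ is a volume form and
$\ker(\omega)\subset\ker(d\alpha)$. Its Reeb vector field is the generator
$X$ of $\ker(\omega)$ with $\alpha(X)=1$.
\end{definition}

Such a Reeb vector field is geodesible and preserves a volume. In dimension
three, M. Hutchings and Taubes \cite{huta} proved that it has a periodic
orbit unless $M$ is a torus bundle over the circle. A. Rechtman \cite{rech}
obtained the same conclusion for $C^\omega$ geodesible vector fields and
classified the exceptional manifolds in the volume preserving case. She
also observed that a minimal geodesible flow on a closed 3-manifold is a
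suspension. (A flow is minimal if each of its orbits is dense.) Our main
result shows that in higher dimensions stability, real analyticity and
Weinstein's hypothesis together do not force even one non trivial closed
invariant set.

\begin{Theorem}\label{minimal}
For every $n\geq 3$ there is a closed manifold $M$ of dimension $2n+1$ with
$H^1(M;\rr)=0$, and a real analytic stable Hamiltonian structure
$(\alpha,\omega)$ on $M$, whose Reeb flow is minimal, uniquely ergodic and
mixing. The flow has no global cross section, and neither has its lift to
any finite cover.
\end{Theorem}

In Hamiltonian terms, $\omega+d(s\alpha)$ will be a symplectic form on
$(-1,\infty)\times M$, and the flow of the proper function $s$ will be
minimal and mixing on \emph{every} level.

The next statement measures the distance between theorem \ref{minimal} and
Weinstein's conjecture.

\begin{Theorem}\label{exact}
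Let $(\alpha,\omega)$ be a stable Hamiltonian structure on a closed
manifold, with $\omega$ exact. If its Reeb flow has a dense orbit, then
$\alpha$ is a contact form.
\end{Theorem}

Thus the condition $H^2(M;\rr)=0$ cannot be added to theorem \ref{minimal}
without disproving the conjecture. We do not settle the conjecture: in our
examples the class of $\omega$ is not zero.

There is a second natural way of relaxing the contact condition. A 1-form
$\alpha$ has \emph{constant class} $2r+1$ if $\alpha\wedge(d\alpha)^r$
never vanishes and $(d\alpha)^{r+1}=0$. Then
$\ker(\alpha)\cap\ker(d\alpha)$ is tangent to a foliation $\FF$ of
codimension $2r+1$, and $\alpha$ is a contact form on every transversal. We
will call any solution of (\ref{reeb}) a Reeb vector field of $\alpha$. All
of them induce the same flow on the space of leaves, so the weakest
statement one can hope for is that some orbit returns to its own leaf. This
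is false.

\begin{Theorem}\label{class}
For every $r\geq 1$ there is a closed manifold $M$ and a real analytic
1-form $\alpha$ of constant class $2r+1$ with the following property. If
$\phi_t$ is the flow of any Reeb vector field of $\alpha$, then $p$ and
$\phi_t(p)$ lie on different leaves of $\FF$, for all $p\in M$ and all
$t\neq 0$. For $r\geq 2$ we can ask that $H^1(M;\rr)=0$, and for $r=2$ we
can take the form of theorem \ref{minimal}.
\end{Theorem}

In particular, every stable Hamiltonian structure whose 1-form is the one
of theorem \ref{minimal} is aperiodic.

Let us place these statements among the known results on closed manifolds.

\medskip
{\small\noindent
\begin{tabularx}{\textwidth}{|l|X|X|}
\hline
 & {\bf Dimension three} & {\bf Higher dimensions}\\ \hline
{\bf One energy level} & (1) There are aperiodic levels, even in $\rr^4$.
 & (2) There are aperiodic levels, even in $\rr^{2n}$.\\ \hline
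{\bf Stable} & (3) Aperiodic flows live on torus bundles, and minimal ones
 are suspensions. & (4) Theorem \ref{minimal}.\\ \hline
{\bf Contact} & (5) There is always a periodic orbit. & (6) Open.\\ \hline
\end{tabularx}}
\medskip

The first examples for (2) are due to V. L. Ginzburg and M. Herman, see
\cite{ginz}. Smooth examples in $\rr^4$ were found recently by
\'A. Gonz\'alez-Prieto, E. Miranda, D. Peralta-Salas and I. Ramos
\cite{gmpr}. These constructions use plugs, and the levels they produce are
not stable. Result (3) is contained in \cite{huta,rech}. The aperiodic
flows were studied further by R. Cardona and Rechtman \cite{care}, and
\cite{euler} treats the larger class of steady Euler flows. The classical
aperiodic stable levels are the linear flows on tori of E. Zehnder
\cite{zehn} and Herman \cite{herm}, which have a cross section. The
classical minimal level without a cross section is the horocycle flow,
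which is not stable. Section 4 of \cite{ginz} lists these examples and their
relatives. We know of no earlier minimal stable Hamiltonian flow without a
cross section.

The idea of the construction is to make the horocycle flow stable by adding
a translation to it. The group $\SL\ltimes\rr^2$ has a left invariant
contact form whose Reeb flow is unipotent and covers the horocycle flow.
To obtain a compact quotient we add a second copy of $\rr^2$ and use a
lattice coming from a quaternion algebra. The area form of the new plane is
invariant, and it completes $d\alpha$ to a form of maximal rank.

The ingredients are classical. For invariant contact forms on Lie groups we
refer to A. Diatta \cite{diat}. Our lattices are those of M. Kuga's
families of abelian surfaces \cite{kuga}. Ratner's theorem was applied to
the non compact quotient of $\SL\ltimes\rr^2$ by its integer points by N. Elkies
and C. McMullen \cite{elmc}, and our list of intermediate subgroups follows
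the same pattern.

In section \ref{examples} we recall some facts and examples. The structure
$(\alpha,\omega)$ is built in section \ref{construction}, and theorem
\ref{minimal} is proved in section \ref{dynamics}. Sections \ref{leafwise}
and \ref{exactcase} contain the proofs of theorems \ref{class} and
\ref{exact}, respectively.

\section{Geodesible vector fields and stability}
\label{examples}

Equations (\ref{reeb}) say that the orbits of $X$ are unit speed geodesics
for any metric in which $X$ has length one and is orthogonal to
$\ker(\alpha)$, see \cite{gluc,rech}. They imply $L_X\alpha=0$. Hence the
set where the rank of $d\alpha$ is smallest is closed and invariant, and
the form of a minimal geodesible flow always has constant class. In
dimension three this leaves only closed forms and contact forms. In higher
dimensions there are intermediate cases, and our examples will have class
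five.

The following examples explain what has to be achieved.

\begin{enumerate}
\item {\it Suspensions.} The mapping torus of a symplectic diffeomorphism
has a stable Hamiltonian structure with $\alpha$ closed. A minimal
translation of $\ttt^{2n}$ gives a minimal Reeb flow. Here $H^1\neq 0$, and
the flow is not mixing because it projects onto a rotation of the circle.

\item {\it Horocycle flows.} Let $\Gamma$ be a cocompact lattice in $\SL$,
and put
$$
n_t=\begin{pmatrix}1&t\\0&1\end{pmatrix}.
$$
The flow $\Gamma g\mapsto\Gamma gn_t$ on $\Gamma\backslash\SL$ preserves a
volume, and it is minimal by a theorem of G. A. Hedlund \cite{hedl}. By
result (3) of the introduction, no reparameterization of it is geodesible.

\item {\it Products.} The product of a horocycle flow with the Reeb flow of
a contact form is geodesible and aperiodic. But the manifold has even
dimension, and the obvious invariant 2-form has a two dimensional kernel.
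The difficulty is to have at the same time the form $\alpha$ and a closed
2-form whose kernel is exactly the direction of the flow.
\end{enumerate}

\section{A stable Hamiltonian structure over the horocycle flow}
\label{construction}

\subsection{The contact form}

Let $Y=\SL\times\rr^2$, with points $(g,x)$. Define five 1-forms on $Y$ by
$$
g^{-1}dg=\begin{pmatrix}a&b\\c&-a\end{pmatrix}
\qquad\mbox{and}\qquad
g^{-1}dx=\begin{pmatrix}\xi_1\\ \xi_2\end{pmatrix}.
$$
They form a coframe, and are invariant under the maps
$(g,x)\mapsto(\gamma g,\gamma x+w)$ for $\gamma\in\SL$ and $w\in\rr^2$.
Differentiating, we find
\begin{equation}\label{structure}
db=-2a\wedge b,\qquad dc=2a\wedge c,\qquad
d\xi_2=a\wedge\xi_2-c\wedge\xi_1.
\end{equation}

\begin{lemma}\label{contact}
The form $\alpha=\frac13(b+2\xi_2)$ is a contact form on $Y$. Its Reeb flow
is
\begin{equation}\label{flow}
(g,x)\longmapsto(gn_t,\;x+gw_t),\qquad\mbox{where}\quad
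w_t=\begin{pmatrix}t^2/2\\ t\end{pmatrix}.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{structure}),
$$
d\alpha=\tfrac23\big(a\wedge(\xi_2-b)-c\wedge\xi_1\big).
$$
The forms $\alpha$, $a$, $\xi_2-b$, $c$ and $\xi_1$ are a coframe, so
$\alpha$ is a contact form. Since $w_s+n_sw_t=w_{s+t}$, formula
(\ref{flow}) defines a flow. On its generator $b$ and $\xi_2$ take the
value one, while $a$, $c$ and $\xi_1$ vanish. Thus the generator satisfies
(\ref{reeb}).
\end{proof}

\subsection{The lattice}

Let $V$ be the algebra of real $2\times2$ matrices. Let $D$ be the
quaternion algebra over $\qq$ of discriminant six, let $\OO\subset D$ be a
maximal order, and fix an isomorphism $D\otimes\rr\simeq V$. Put
$\Gamma=\OO\cap\SL$. We will use the following classical facts, for which
we refer to chapter IV of \cite{vign} and to \cite{alba}.
\begin{itemize}
\item[(i)] The ring $\OO$ is a lattice in $V$, and $D=\qq\OO$ is a division
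algebra. In particular every non zero element of $D$ is an invertible
matrix.
\item[(ii)] The group $\Gamma$ is a cocompact lattice in $\SL$, and
$\Gamma/\{\pm I\}$ has signature $(0;2,2,3,3)$. That is,
$$
\Gamma/\{\pm I\}=\langle\, \gamma_1,\gamma_2,\gamma_3,\gamma_4\mid
\gamma_1^2=\gamma_2^2=\gamma_3^3=\gamma_4^3=
\gamma_1\gamma_2\gamma_3\gamma_4=1\,\rangle.
$$
\end{itemize}

\begin{lemma}\label{arith}
\begin{itemize}
\item[(a)] The only unipotent element of $\Gamma$ is the identity.
\item[(b)] The action of $\Gamma$ on the torus $V/\OO$ by left
multiplication induces a free action on its non trivial characters.
\item[(c)] Every non zero left ideal $W$ of $V$ has dense image in $V/\OO$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\gamma\in\Gamma$ is not the identity, $\gamma-I$ is an invertible
matrix by (i). This proves (a). It also shows that $\gamma-I$ maps $V/\OO$
onto itself, so a character fixed by $\gamma$ is trivial. This is (b).

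The closure of the image of $W$ is a subtorus. Its Lie algebra $W'$ is the
smallest subspace of $V$ that contains $W$ and is spanned by elements of
$D$. For $d\in D\setminus\{0\}$ we have $dW=W$ and $dD=D$, so $dW'=W'$.
Then $W'\cap D$ is a non zero left ideal of the division algebra $D$.
It is all of $D$, and $W'=V$.
\end{proof}

The next lemma is only needed in dimensions greater than seven.

\begin{lemma}\label{dense}
For every $m\geq 0$ there is a homomorphism $\rho:\Gamma\to SO(3)^m$ with
dense image.
\end{lemma}

\begin{proof}
Let $S$ and $R$ be rotations of orders two and three, whose axes form an
angle $\theta\in(0,\frac\pi2)$. By (ii), sending
$\gamma_1,\gamma_2,\gamma_3,\gamma_4$ to $S,S,R,R^{-1}$ defines a
homomorphism $\rho_\theta:\Gamma\to SO(3)$. The trace of $SR$ is
$3\cos^2\theta-1$. Choose $\cos\theta$ transcendental, so that $SR$ has
infinite order. An infinite proper closed subgroup of $SO(3)$ preserves a
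line. The only line preserved by $R$ is its axis, which $S$ does not
preserve. Hence $\rho_\theta$ has dense image.

Take $m$ different such angles and let $\rho$ be the product of the
corresponding homomorphisms. Let $L$ be the closure of its image and
$p_j:L\to SO(3)$ the projections, which are onto. For $i\neq j$, the group
$p_i(\ker p_j)$ is normal in the simple group $SO(3)$. If it were trivial,
$p_i$ would be the composition of $p_j$ with a continuous automorphism of
$SO(3)$. These are inner, and the traces of $\gamma_1\gamma_3$ in the two
representations are different. Thus $p_i(\ker p_j)=SO(3)$.

If two normal subgroups of $L$ are mapped onto $SO(3)$ by $p_i$, then so is
their intersection, because it contains their commutators. Therefore $p_i$
maps $\bigcap_{j\neq i}\ker p_j$ onto $SO(3)$. So $L$ contains every factor
of $SO(3)^m$.
\end{proof}

\subsection{The manifold}

Fix $n\geq3$, put $m=n-3$ and $K=SO(3)^m$, and take $\rho$ as in lemma
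\ref{dense}. Let $G$ be the group $\SL\times V\times K$ with the product
$$
(g,v,k)(g',v',k')=(gg',\;v+gv',\;kk').
$$
By (i) and (ii),
$$
\Lambda=\{(\gamma,\lambda,\rho(\gamma))\mid\gamma\in\Gamma,\
\lambda\in\OO\}
$$
is a cocompact lattice in $G$. It acts freely and properly on
$$
\widetilde M=G/SO(2)^m=\SL\times V\times(\sss^2)^m,
$$
and we define $M=\Lambda\backslash\widetilde M$. This is a closed real
analytic manifold of dimension $7+2m=2n+1$. It is a fiber bundle over
$N=\Gamma\backslash\SL$, with fiber $\ttt^4\times(\sss^2)^m$.

Write $x$ and $y$ for the two columns of $v\in V$. Then
$$
\widetilde M=Y\times F,\qquad\mbox{where}\quad F=\rr^2\times(\sss^2)^m,
$$
the coordinates being $(g,x)$ on $Y$ and $y=(y_1,y_2)$ on the plane in $F$.
The group $\Lambda$ acts on each of the two factors. On $Y$ it preserves
$\alpha$. On $F$ it preserves the symplectic form $\tau$ given by the sum
of $dy_1\wedge dy_2$ and the area forms of the spheres. Thus $\alpha$ and
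$\tau$ descend to real analytic forms on $M$, and we put
$$
\omega=d\alpha+\tau.
$$

\begin{proposition}\label{stable}
The pair $(\alpha,\omega)$ is a stable Hamiltonian structure on $M$, and
$\alpha$ has constant class five. The Reeb flow is induced by right
multiplication by the one parameter subgroup
$$
u_t=\big(n_t,\;(w_t,0),\;1\big)
$$
of $G$. It has no global cross section in any finite cover of $M$.
\end{proposition}

\begin{proof}
The first assertions can be checked on $Y\times F$, the product of a
contact manifold and a symplectic manifold. There the kernel of $\omega$ is
spanned by the Reeb vector field of $Y$, and $\alpha\wedge\omega^n$ is a
positive multiple of the volume form
$\alpha\wedge(d\alpha)^2\wedge\tau^{n-2}$. The formula for the flow is
lemma \ref{contact}.

Since $\tau^n=0$, the form $\omega^n$ is exact. It restricts to a volume
form on any hypersurface transverse to the flow. By Stokes' theorem there
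is no closed transverse hypersurface, in $M$ or in a finite cover.
\end{proof}

The same computation shows that
$\omega+d(s\alpha)=ds\wedge\alpha+(1+s)d\alpha+\tau$ is symplectic for
$s>-1$, and that all the levels of $s$ carry the same characteristic flow.

\begin{proposition}\label{betti}
We have $H^1(N;\rr)=0$ and $H^1(M;\rr)=0$.
\end{proposition}

\begin{proof}
Let $Z$ be the generator of the right action of $SO(2)$ on $N$, normalized
by $a(Z)=0$ and $c(Z)=-b(Z)=1$. The form $\kappa=\frac12(c-b)$ has
$d\kappa=a\wedge(b+c)$, so it is a contact form whose Reeb vector field is
$Z$.

By averaging, every class in $H^1(N;\rr)$ contains a closed form $\beta$
that is invariant under $SO(2)$. The function $\beta(Z)$ is constant, and
$$
0=\int_N\beta\wedge d\kappa=\beta(Z)\int_N\kappa\wedge d\kappa.
$$
Thus $\beta(Z)=0$, and $\beta$ comes from a closed $\Gamma$-invariant form
$df$ on the hyperbolic plane $\SL/SO(2)$. The map
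$\gamma\mapsto f\circ\gamma-f$ is a homomorphism from $\Gamma/\{\pm I\}$ to
$\rr$. It is zero, since by (ii) this group is generated by elements of
finite order. So $f$ defines a function on $N$, and $\beta$ is exact.

The Leray--Serre sequence of $M\to N$ now shows that $H^1(M;\rr)$ injects
into the part of $H^1(\ttt^4\times(\sss^2)^m;\rr)=V^*$ that is fixed by the
monodromy group $\Gamma$. This part is zero, because $-I\in\Gamma$.
\end{proof}

\section{Minimal volume preserving $C^\omega$ vector fields}
\label{dynamics}

In this section we prove theorem \ref{minimal}. We will work on
$\Lambda\backslash G$, a principal $SO(2)^m$-bundle over $M$, with the flow
of $u_t$. Besides Hedlund's theorem we need the following two results.

\begin{theorem}[Ratner \cite{ratn}]\label{ratner}
Let $\Lambda$ be a lattice in a connected Lie group $G$, and let $u_t$ be a
one parameter subgroup whose adjoint action is unipotent. Every ergodic
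$u_t$-invariant probability measure on $\Lambda\backslash G$ is the
$H$-invariant probability measure on a closed orbit of a closed connected
subgroup $H$ that contains $\{u_t\}$.
\end{theorem}

\begin{theorem}[Howe, Moore \cite{homo}]\label{moore}
The matrix coefficients of a unitary representation of $\SL$ without non
zero invariant vectors tend to zero at infinity.
\end{theorem}

Theorem \ref{ratner} applies to our flow. Indeed, $u_t$ commutes with $K$,
and the embedding
$(g,v)\mapsto\left(\begin{smallmatrix}g&v\\0&I\end{smallmatrix}\right)$ of
$\SL\ltimes V$ in $SL(4,\rr)$ sends it to an upper triangular unipotent
matrix.

\begin{proposition}\label{unique}
The Haar measure is the only $u_t$-invariant probability measure on
$\Lambda\backslash G$.
\end{proposition}

\begin{proof}
It is enough to consider an ergodic measure. Let $H$ be the group given by
theorem \ref{ratner}, $\mathfrak h$ its Lie algebra and $A$ the compact
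$H$-orbit that supports the measure. We have to prove that $H=G$. We will
use several times that a connected Lie subgroup acting transitively on a
quotient by a lattice is the whole group. This holds because countably many
translates of a subgroup of smaller dimension have measure zero.

\medskip\noindent{\bf The case $m=0$.}
The projection of $A$ to $N$ is compact and invariant under the horocycle
flow. By Hedlund's theorem it is all of $N$, so $\mathfrak h$ projects onto
$\sltwo$. Let $W=\mathfrak h\cap V$. The bracket of $(B,v)\in\mathfrak h$
with $w\in V$ is the matrix product $Bw$. Since $\sltwo$ and the identity
span $V$, we get that $W$ is a left ideal of $V$. There are two
possibilities.

\begin{itemize}
\item[(I)] $W=0$. Then $\mathfrak h$ is the graph of a linear map
$z:\sltwo\to V$ satisfying $z([B,B'])=Bz(B')-B'z(B)$. By Whitehead's lemma
there is $v_0\in V$ such that $z(B)=Bv_0$ for all $B$. The generator of
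$u_t$ lies in $\mathfrak h$, so
$$
\begin{pmatrix}0&1\\0&0\end{pmatrix}v_0=
\begin{pmatrix}0&0\\1&0\end{pmatrix}.
$$
The second row of the left side is zero. This case is impossible.

\item[(II)] $W\neq0$. If $\Lambda(g,v)$ belongs to $A$, so do the points
$\Lambda(g,v+gw)$ for $w\in W$, and $gW=W$. By lemma \ref{arith}(c) these
points are dense in the torus that lies over $\Gamma g$. Since $A$ is
closed and projects onto $N$, it is all of $\Lambda\backslash G$. Thus
$H=G$.
\end{itemize}

This proves the proposition for $m=0$. Every non empty closed invariant set
carries an invariant probability measure, and the Haar measure has full
support. So the flow is minimal in this case.

\medskip\noindent{\bf The general case.}
Write $G=G_0\times K$ with $G_0=\SL\ltimes V$, and denote the Lie algebras
of the factors by $\mathfrak g_0$ and $\mathfrak k$. Forgetting $K$, we map
$A$ to a closed invariant set of the minimal flow just considered. Hence
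$\mathfrak h$ projects onto $\mathfrak g_0$.

Let $\mathfrak k_0=\mathfrak h\cap\mathfrak k$, and let $\mathfrak k_1$ be
the projection of $\mathfrak h$ to $\mathfrak k$. Then $\mathfrak k_0$ is
an ideal of $\mathfrak k_1$, and $\mathfrak h$ defines a surjective
homomorphism $\mathfrak g_0\to\mathfrak k_1/\mathfrak k_0$. The target is a
compact Lie algebra, so the kernel contains $\sltwo$. The ideal generated
by $\sltwo$ is all of $\mathfrak g_0$. Therefore
$\mathfrak k_1=\mathfrak k_0$ and $G_0\subset H$.

The preimage in $G$ of a $G_0$-orbit has the form
$G_0\times\rho(\Gamma)k$, which is dense by lemma \ref{dense}. We conclude
that $A=\Lambda\backslash G$ and $H=G$.
\end{proof}

The translation part of $u_t$ has now been used twice. It made the flow a
Reeb flow in lemma \ref{contact}, and it excluded case (I). Without it, the
zero section $\{v=0\}$ would be invariant.

\begin{proposition}\label{mixing}
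The flow of $u_t$ on $\Lambda\backslash G$ is mixing for the Haar measure.
\end{proposition}

\begin{proof}
Write $L^2(\Lambda\backslash G)=\mathcal H_0\oplus\mathcal H_1$, where
$\mathcal H_0$ consists of the functions that do not depend on $v$, and
$\mathcal H_1$ of those with mean zero on almost every torus. Both
subspaces are invariant under $G$, since $V$ is a normal subgroup.

On $\mathcal H_0=L^2(\Gamma\backslash(\SL\times K))$ the flow acts through
$n_t\in\SL$. A vector that is invariant under $\SL$ is a function on $K$
invariant under the dense subgroup $\rho(\Gamma)$, so it is constant. By
theorem \ref{moore}, the correlations of functions in $\mathcal H_0$ with
mean zero tend to zero.

For a non trivial character $\chi$ of $V/\OO$ and a continuous function
$\varphi$ with compact support on $\SL\times K$, consider the locally
finite sum
$$
P_{\varphi,\chi}(g,v,k)=\sum_{\gamma\in\Gamma}
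\varphi(\gamma g,\rho(\gamma)k)\,\chi(\gamma v).
$$
It belongs to $\mathcal H_1$. For any $f\in L^2(\Lambda\backslash G)$,
unfolding the sum gives
\begin{equation}\label{unfold}
\langle P_{\varphi,\chi}(\,\cdot\,u_t),f\rangle=
\int_{\SL\times K}\int_{V/\OO}
\varphi(gn_t,k)\,\chi\big(v+(gw_t,0)\big)\,\overline{f(g,v,k)}
\,dv\,dg\,dk.
\end{equation}
Taking $t=0$, we see that if $f$ is orthogonal to all the
$P_{\varphi,\chi}$, then all its non trivial Fourier coefficients along the
tori vanish. So these functions span a dense subspace of $\mathcal H_1$.

Now put $f=P_{\psi,\chi'}$ in (\ref{unfold}). The integral over $V/\OO$
removes all the terms of the sum defining $f$, except those with
$\chi'\circ\gamma=\chi$. By lemma \ref{arith}(b) there is at most one such
$\gamma$. If there is one, the absolute value of (\ref{unfold}) is at most
$$
\int_{\SL\times K}|\varphi(gn_t,k)|\,|\psi(\gamma g,\rho(\gamma)k)|
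\,dg\,dk.
$$
This is zero for $|t|$ large, because $n_t$ leaves every compact set. By
density, all correlations in $\mathcal H_1$ tend to zero.
\end{proof}

\begin{proof}[Proof of theorem \ref{minimal}]
Take $M$, $\alpha$ and $\omega$ as in section \ref{construction}. By
propositions \ref{stable} and \ref{betti}, only minimality, unique
ergodicity and mixing remain to be checked. The Reeb flow is the quotient
of the flow on $\Lambda\backslash G$ by the compact group $SO(2)^m$, which
commutes with it. So it is mixing by proposition \ref{mixing}. An invariant
probability measure on $M$ has a unique $SO(2)^m$-invariant lift, and this
lift is invariant under $u_t$. By proposition \ref{unique} the normalized
volume $\alpha\wedge\omega^n$ is the only invariant probability measure.
Its support is $M$, hence the flow is minimal.
\end{proof}

\section{Aperiodic forms of constant class}
\label{leafwise}

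\begin{proof}[Proof of theorem \ref{class}]
We distinguish three cases.

\begin{itemize}
\item[(I)] $r=2$. Take $M$ and $\alpha$ as in section \ref{construction}.
The leaves of $\FF$ are the images in $M$ of the sets $\{(g,x)\}\times F$.
Two Reeb vector fields of $\alpha$ differ by a vector field tangent to
$\FF$. So the lift to $Y\times F$ of any of their flows projects to the
flow (\ref{flow}) on $Y$. If an orbit returns to its leaf at time $t$,
there are $g\in\SL$ and $\gamma\in\Gamma$ with $gn_t=\gamma g$. Then
$\gamma=gn_tg^{-1}$ is unipotent, and $t=0$ by lemma \ref{arith}(a).

\item[(II)] $r>2$. By (\ref{structure}) the form $dc$ has rank two on $N$.
Its kernel is the direction of the horocycle flow, on which $c$ vanishes.
On $M'=M\times N^{r-2}$ put
$$
\alpha'=\alpha+c_1+\cdots+c_{r-2},
$$
where $c_j$ is the form $c$ on the $j$-th copy of $N$. The rank of
$d\alpha'$ is $2r$ and $\alpha'$ does not vanish on its kernel, so
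$\alpha'$ has constant class $2r+1$. Its leaves are the products of a leaf
of $\FF$ with $r-2$ horocycles. The projection to $M$ of an orbit of a Reeb
vector field of $\alpha'$ is a curve whose velocity satisfies (\ref{reeb})
for $\alpha$. The argument of case (I) applies to this curve. Finally,
$H^1(M';\rr)=0$ by proposition \ref{betti}.

\item[(III)] $r=1$. We use a solvable lattice that is familiar from the
theory of affine Lie foliations, see \cite{meig}. Take a totally real cubic
field, with embeddings $\sigma_1,\sigma_2,\sigma_3$, ring of integers $R$
and group of totally positive units $U$. Let
$E=\{s\in\rr^3\mid s_1+s_2+s_3=0\}$. The group $R\rtimes U$ acts on
$\rr^3\times E$ by
$$
x_i\mapsto\sigma_i(u)x_i+\sigma_i(\lambda),\qquad
s_i\mapsto s_i+\log\sigma_i(u).
$$
By Dirichlet's unit theorem the quotient is a closed 5-manifold, a
$\ttt^3$-bundle over $\ttt^2$. The form
$$
\alpha=ds_2+e^{-s_1}dx_1
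$$
is invariant and has constant class three. On $\rr^3\times E$ its leaves
are the levels of $(s_1,s_2,x_1)$. The flow of any Reeb vector field
preserves $s_1$ and adds $t$ to $s_2$. A return to the same leaf at time
$t$ gives a unit $u$ with $\sigma_1(u)=1$ and $\sigma_2(u)=e^t$. Since
$\sigma_1$ is injective, $u=1$ and $t=0$. \qedhere
\end{itemize}
\end{proof}

\section{Exact stable Hamiltonian structures}
\label{exactcase}

In dimension three the function $d\alpha/\omega$ is a first integral, and
this is the starting point of \cite{huta,rech}. Its analogues in higher
dimensions are the coefficients of the polynomial $P$ below. Such integrals
were used by K. Cieliebak, U. Frauenfelder and G. Paternain \cite{cfp}, and
by Cardona and F. Gironella \cite{cagi}. We combine them with Stokes'
theorem.

\begin{proof}[Proof of theorem \ref{exact}]
Let $X$ be the Reeb vector field, $\mu=\alpha\wedge\omega^n$ and
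$\omega=d\beta$. Put $\beta_t=\beta+t\alpha$ and $\omega_t=d\beta_t$. Write
$$
\alpha\wedge\omega_t^n=P(t)\,\mu.
$$
The coefficients of the polynomial $P$ are first integrals of $X$, because
$\alpha$ and $\omega$ are invariant. Since there is a dense orbit, they are
constant. Moreover $P(0)=1$.

We compute $Q(t)=\int\beta_t\wedge\omega_t^n$ in two ways. As
$\iota_X\omega_t=0$, we have
$\beta_t\wedge\omega_t^n=\beta_t(X)\,\alpha\wedge\omega_t^n$. If $e$
denotes the mean of $\beta(X)$ with respect to $\mu$, this gives
$$
Q(t)=(t+e)P(t)\int\mu.
$$
On the other hand, by Stokes' theorem,
$$
Q'(t)=\int\alpha\wedge\omega_t^n+
n\int\beta_t\wedge d\alpha\wedge\omega_t^{n-1}=(n+1)P(t)\int\mu.
$$
Hence $(t+e)P'(t)=nP(t)$. Comparing the leading coefficients, we see that
the non zero polynomial $P$ has degree exactly $n$. Its coefficient of
degree $n$ is $\alpha\wedge(d\alpha)^n/\mu$, which is therefore a non zero
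constant.
\end{proof}

We end by locating the point where the construction falls short of a
contact form. The restriction of $\omega$ to a torus $V/\OO$ is the linear
form $dy_1\wedge dy_2$. Its kernel consists of singular matrices, so by (i)
it contains no non zero vector of $\OO$. Thus $[\omega]$ is not
proportional to a rational class. The same property of $D$ excludes
unipotent elements from $\Gamma$, and with them the periodic orbits.

We do not know whether a stable Hamiltonian structure with rational
$[\omega]$ on a closed manifold can be aperiodic. A negative answer would
contain Weinstein's conjecture. We also do not know whether theorem
\ref{minimal} holds in dimension five.

\end{document}
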